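\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem*{ThA}{Theorem A}
\newtheorem*{ThB}{Theorem B}
\newtheorem*{ThC}{Theorem C}
\newtheorem*{Conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\pr}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title[Analytic gradients of circle-valued maps]
{Incidence coefficients and zeta functions of real-analytic gradients of circle-valued maps are arbitrary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:M\to S^1$ be a Morse map on a closed Riemannian manifold. Novikov conjectured that for real-analytic data the incidence coefficients of the Novikov complex are convergent power series. We show that this is false, and that analyticity puts no restriction on an incidence coefficient. The first main result says that on every orientable manifold of dimension at least six, and in every indivisible cohomology class, every integral Laurent series is an incidence coefficient of an analytic Morse map with respect to an analytic metric. The second says that every integral power series with constant term $1$ is the Lefschetz zeta function of an analytic Kupka--Smale gradient; on the six-dimensional torus two critical points suffice. We also obtain counterexamples for the flat metric on a torus.
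\end{abstract}
\maketitle

\section{Introduction}

Morse--Novikov theory attaches two kinds of power series to the gradient flow of a circle-valued map. One counts trajectories joining critical points, and the other counts closed orbits. This paper determines which series occur when the map and the metric are real-analytic. We recall the definitions and the problem first, and state the results in Subsection \ref{su:results}.

\subsection{Novikov complex and zeta function}

Let $M$ be a closed connected manifold, and let $f:M\to S^1=\R/\Z$ be a Morse map whose class $\xi\in H^1(M;\Z)$ is indivisible. Let $v$ be the gradient of $f$ for a Riemannian metric. We work with the downward field $X=-v$. Its unstable and stable manifolds are denoted by $W^u(p)$ and $W^s(p)$, so that $\ind p=\dim W^u(p)$. The \emph{transversality condition} requires $W^u(p)\pitchfork W^s(q)$ for all critical points $p,q$.

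Let $\bar M$ be the infinite cyclic covering defined by $\xi$, and let $t$ be the deck transformation which lowers a lift of $f$ by $1$. Choose lifts $\bar p$ of the critical points and orient the unstable manifolds. Assume the transversality condition. For $\ind p=\ind q+1$, let $N_n(p,q)$ be the algebraic number of trajectories from $\bar p$ to $t^n\bar q$. The \emph{incidence coefficients}
\[
N(p,q)=\sum_n N_n(p,q)\,t^n\in\Z((t))
\]
are the matrix entries of the differential of the Novikov complex \cite{No1}. Other choices of lifts and orientations multiply $N(p,q)$ by $\pm t^k$.

If, in addition, all closed orbits are hyperbolic, we call $v$ a \emph{Kupka--Smale gradient}. Its \emph{Lefschetz zeta function} is
\[
\zeta_L(-v)=\exp\sum_\gamma \frac{\epsilon(\gamma)}{m(\gamma)}\,t^{-\xi(\gamma)}\in 1+t\Z[[t]],
\]
where $\gamma$ runs over the closed orbits of $X$, $\epsilon(\gamma)$ is the Poincar\'e index and $m(\gamma)$ is the multiplicity. Hutchings and Lee \cite{HL}, Pajitnov \cite{Pa3} and Hutchings \cite{Hu} expressed $\zeta_L(-v)$ through the torsion of the Novikov complex. These are identities between formal series.

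\subsection{The exponential growth conjecture}

Novikov expected these series to converge. His published formulation \cite[p.~229]{No2}, discussed in \cite[Ch.~1]{Pa2}, amounts to the following.

\begin{Conj}[Novikov]
If $f$ is real-analytic, then every $N(p,q)$ converges in a punctured neighborhood of $t=0$. Equivalently, $N_n(p,q)$ grows at most exponentially with $n$.
\end{Conj}

We shall require the metric to be real-analytic too, which only weakens the conjecture. Burghelea and Haller \cite[\S 8.2]{BH2} conjectured exponential growth for smooth Kupka--Smale gradients, both for the incidence coefficients and for the algebraic count of closed orbits.

Pajitnov \cite{Pa1,Pa2} proved that the incidence coefficients are rational functions for a $C^0$-open and dense set of gradients. Burghelea and Haller \cite{BH1} proved convergence under a hypothesis on the volume growth of unstable manifolds. In the other direction, Pajitnov \cite{Pa4} gave examples with arbitrarily small positive radius of convergence.

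\subsection{Statement of results}\label{su:results}

From now on \emph{analytic} means real-analytic.

\begin{ThA}
Let $M$ be a closed connected orientable analytic manifold of dimension $m\ge6$. Let $\xi\in H^1(M;\Z)$ be indivisible, and let $a\in\Z((t))$ be arbitrary. There are an analytic Morse map $f:M\to S^1$ in the class $\xi$ and an analytic metric on $M$ such that:
\begin{enumerate}
\item the gradient of $f$ satisfies the transversality condition and has no closed orbits;
\item $N(p,q)=a$ for two critical points $p,q$ of indices $3$ and $2$, with suitable lifts and orientations.
\end{enumerate}
\end{ThA}

The choice $a=\sum n!\,t^n$ disproves Novikov's conjecture. Closed orbits behave no better.

\begin{ThB}
Let $M$ be the torus $T^6$, or a closed connected orientable analytic manifold of dimension at least $7$. Let $\xi\in H^1(M;\Z)$ be indivisible, and let $w\in1+t\Z[[t]]$ be arbitrary. There are an analytic Morse map $f$ in the class $\xi$ and an analytic metric such that the gradient $v$ is Kupka--Smale and
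\[
\zeta_L(-v)=w .
\]
For $M=T^6$ the map $f$ can be chosen with exactly two critical points.
\end{ThB}

Thus both parts of the conjecture of Burghelea and Haller fail, already for analytic data. The freedom to choose the metric is not responsible for the divergence:

\begin{ThC}
There is an integer $d$ with the following property. For every $w\in1+t\Z[[t]]$ there is an analytic function $\varphi$ on the flat torus $\R^d/\Z^d$ such that $x_1+\varphi$ is a Morse map to $S^1$, its Euclidean gradient satisfies the transversality condition, and $w$ is one of its incidence coefficients.
\end{ThC}

We do not treat dimensions below six. Our examples are not generic, so they do not decide the version of the conjecture for generic data recorded by Arnold \cite{Ar}.

Here is the idea of the proofs. The trace of a stable manifold on a cross-section is a cell with boundary, so $N_n(p,q)$ behaves like a linking number with that boundary. If a curve in $W^u(p)$ runs exactly along the boundary, an arbitrarily small displacement can give this linking number any value. We need such a coincidence for every $n$, and the displacements for different $n$ must be independent. In the analytic category they cannot be separated by their supports, so we separate them by their Fourier spectra. We build a flow in which the trajectories of the $n$-th family project to closed geodesics of slope $1/n$ on a two-dimensional torus. The displacement is the integral of one analytic function along these geodesics, and different slopes involve disjoint sets of its Fourier coefficients.

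\subsection{Related work}

Kozlovski \cite{Ko} showed that the number of intersections of a curve with the iterates of another curve, under an analytic map of a surface, can grow arbitrarily fast. The idea of making Fourier modes resonate with rational rotations comes from that example. There the intersection points cancel algebraically, and a different mechanism is needed for signed counts. The effect of a homoclinic trajectory on the Novikov complex and on the zeta function, which underlies Theorem B, is studied in \cite{Hu} and \cite{LM}. Brooks and Maas \cite{BM} characterized the vector fields which are gradients of a given function. Proposition \ref{p:gradient} is a global analytic counterpart of their result.

\section{Preliminaries on analytic flows}

In this section we explain how to glue analytic flows, and how to recognize the result as the gradient flow of an analytic map for an analytic metric.

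\subsection{Approximation}

We use two classical results.

The first is a consequence of Grauert's embedding theorem \cite{Gr}: smooth maps between closed analytic manifolds can be $C^\infty$-approximated by analytic ones. For functions one can also preserve the $2$-jets at finitely many points. In particular, every diffeomorphism is homotopic to an analytic one. So it is enough to construct our examples on some analytic manifold diffeomorphic to $M$.

The second is the pair of Cartan's theorems \cite{Ca,Gr}: a coherent analytic sheaf on an analytic manifold is generated by its global sections and has no higher cohomology.

\begin{lemm}\label{l:relative}
Let $L$ be a closed analytic submanifold of a closed analytic manifold, and let $\varphi$ be a smooth function whose restriction to $L$ is analytic. Then $\varphi$ is a $C^\infty$-limit of analytic functions equal to $\varphi$ on $L$.
\end{lemm}

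\begin{proof}
By Cartan's theorems, $\varphi|L$ has an analytic extension $\varphi_0$, and the ideal sheaf of $L$ has finitely many global generators $l_i$. Hadamard's lemma and a partition of unity give $\varphi-\varphi_0=\sum b_il_i$ with $b_i$ smooth. Now approximate the $b_i$.
\end{proof}

We write $e(\alpha)=\exp(2\pi i\alpha)$. For a function on a torus, put $\|\varphi\|=\sum_\nu|\hat\varphi(\nu)|\exp|\nu|$. Functions of finite norm are analytic and form a separable Banach space. Convergence in this space implies $C^\infty$-convergence.

\subsection{Blocks}

A \emph{block} is a compact analytic manifold with boundary, together with an analytic vector field $X$ transverse to the boundary. The boundary splits into the \emph{entrance} and the \emph{exit}.

Take finitely many blocks, and identify the union of the exits with the union of the entrances by an analytic diffeomorphism. The identified hypersurfaces are called \emph{seams}. Near a seam, use the flow time $\nu$ and a point of the seam as coordinates. These charts are analytically compatible with the interiors of the blocks, and $X=\pr_\nu$ in them. We thus obtain a closed analytic manifold with an analytic vector field.

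\begin{defi}
A smooth function $F$ is a \emph{Lyapunov function} for $X$ if $XF<0$ wherever $X\neq0$, and if at each zero $p$ of $X$ the function $F$ has a nondegenerate critical point with $DX(p)=-g_p^{-1}\Hess F(p)$ for some scalar product $g_p$.
\end{defi}

\begin{lemm}\label{l:fill}
Let $W$ be a compact domain with analytic boundary in a closed analytic manifold. Then $W$ carries the structure of a block with empty exit, which has a Lyapunov function and satisfies the transversality condition. The same holds with empty entrance.
\end{lemm}

\begin{proof}
Take a Morse function on $W$ having $\pr W$ as its regular maximal level, and a metric satisfying the transversality condition. For real-valued Morse functions this condition is open. Approximate the function and the metric by analytic ones, and take minus the gradient. For the second assertion, change the sign.
\end{proof}

\subsection{From Lyapunov functions to gradients}

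\begin{prop}\label{p:gradient}
Let $(M,X)$ be a closed connected manifold glued from blocks, and let $\bar M$ be the covering defined by an indivisible class $\xi$. Suppose that a Lyapunov function $F$ is given on each lifted block, that $F\circ t=F-1$, and that $F$ does not increase when a trajectory crosses a seam. Then $X=-\grad_gf$ for an analytic Morse map $f$ in the class $\xi$ and an analytic metric $g$.
\end{prop}

\begin{proof}
We first smooth $F$. In the collar of a seam we have $\pr_\nu F\le-c<0$ on both sides, and the jump at $\nu=0$ is downward. Convolution in $\nu$ with a narrow kernel gives a smooth function $F'$ with $\pr_\nu F'\le-c$, uniformly close to $F$ away from the seam. Let $\chi(\nu)$ be a cutoff function equal to $1$ near $0$. Then $F+\chi\,(F'-F)$ is smooth, and it is a Lyapunov function if the kernel is narrow enough. It descends to a map $M\to S^1$ in the class $\xi$.

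Approximate this map by an analytic map $f$ with the same $2$-jets at the zeros of $X$. Near a zero, $XF$ is bounded above by a negative definite quadratic form. Hence $f$ is again a Lyapunov function.

Next we solve the equation
\begin{equation}\label{f:metric}
g_0(X,\cdot)=-df
\end{equation}
for an analytic symmetric tensor $g_0$. It is clearly solvable near a point where $X\ne0$. In a chart at a zero $p$, the components $X^i$ generate the maximal ideal, and $-df-g_p(X,\cdot)$ vanishes to second order. So the $k$-th component of this form equals $\sum U_{ijk}X^iX^j$, with analytic coefficients $U_{ijk}=U_{jik}$. The tensor
\[
S_{kl}=\sum_i(U_{ilk}+U_{ikl}-U_{kli})X^i
\]
is symmetric, and $\sum_lS_{kl}X^l=\sum U_{ijk}X^iX^j$. Thus $g_p+S$ solves \eqref{f:metric} near $p$. The kernel of the sheaf morphism $g_0\mapsto g_0(X,\cdot)$ is coherent, so its first cohomology vanishes. Therefore \eqref{f:metric} has a global solution $g_0$.

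Differentiating \eqref{f:metric} at a zero $p$ gives $g_0(p)=g_p>0$. At the other points $g_0(X,X)=-Xf>0$. Take any analytic metric $g_1$, and put
\[
g=g_0+C\bigl(g_1(X,X)\,g_1-g_1(X,\cdot)\otimes g_1(X,\cdot)\bigr).
\]
This tensor still solves \eqref{f:metric}. The form in parentheses is nonnegative. It vanishes only on vectors based at zeros of $X$ and on multiples of $X$, and $g_0$ is positive on all such nonzero vectors. By compactness of the unit sphere bundle, $g$ is positive definite for large $C$.
\end{proof}

\section{A resonant plug}\label{s:plug}

This section describes the block used in both constructions. Let $\Sigma=T^{m-1}$, with coordinates
\[
\theta,\ \tau,\ z\in\R/\Z,\qquad y=y_1+iy_2\in\C/\Z[i],\qquad r\in T^{m-6}.
\]
Let $\sigma:\R/\Z\to[-2,2]$ be a nonconstant analytic function. Put $R=2^{-1/4}$, and let $\Psi$ be the affine Banach space of the functions
\begin{equation}\label{f:psi}
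\psi(\theta,z)=R\,e(z)+\sum_{k\ne0}\ \sum_{j\in\Z}c_{kj}\,e(k\theta+jz),\qquad\|\psi\|<\infty .
\end{equation}
For $\psi\in\Psi$, the \emph{plug} is $P=[-\frac12,\frac12]\times\Sigma$, with first coordinate $x$ and with the flow
\begin{equation}\label{f:plug}
\begin{gathered}
\dot x=\sin^2\pi x+\sigma(\tau)^2\cos^2\pi x,\qquad\dot\theta=1,\qquad\dot\tau=0,\\
\dot z=\sigma(\tau),\qquad\dot y=\psi(\theta,z),\qquad\dot r=0 .
\end{gathered}
\end{equation}
It is a block with entrance $x=-\frac12$ and exit $x=\frac12$. Note that $0\le\dot x\le4$.

\begin{lemm}\label{l:plug}
\begin{enumerate}
\item The plug has no zeros and no closed orbits.
\item A trajectory entering with $\sigma(\tau)=0$ never exits. Any other trajectory entering at $(\theta,\tau,z,y,r)$ exits after the time $T(\tau)=1/|\sigma(\tau)|$, at the point
\[
\Pi(\theta,\tau,z,y,r)=(\theta+T,\ \tau,\ z,\ y+Y,\ r),\qquad
Y=\int_0^T\psi(\theta+\nu,z+\sigma\nu)\,d\nu .
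\]
\item If $\theta=0$ and $\sigma(\tau)=\pm1/n$ for an integer $n\ge1$, then
\begin{equation}\label{f:resonance}
Y=n\sum_{k\ne0}c_{k,\mp kn}\,e(\mp knz).
\end{equation}
\end{enumerate}
\end{lemm}

\begin{proof}
A closed orbit would lie in the set $x=\sigma=0$ and would have an integer period $n$. On this set $z$ is constant, so in time $n$ the coordinate $y$ moves by $nR\,e(z)$. This number is not in $\Z[i]$, because $R^2$ is irrational. This proves (1).

We have $\int_{-1/2}^{1/2}(\sin^2\pi x+\sigma^2\cos^2\pi x)^{-1}dx=1/|\sigma|$. In this time $z$ moves by $\pm1$, which gives (2).

Finally, $\int_0^ne\bigl((k\pm j/n)\nu\bigr)d\nu$ equals $n$ if $kn\pm j=0$, and vanishes otherwise. This gives (3).
\end{proof}

We shall use (3) in the following form. Let $\Phi:\R/\Z\to\C$ be an entire function of mean zero, and add $\frac1n\Phi(nz\mp\theta)$ to $\psi$. For $\theta=0$, \emph{this adds $\Phi(nz)$ to $Y$ when $1/\sigma=\pm n$, and it does not change $Y$ for any other integer value of $1/\sigma$.}

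\section{Proof of Theorem A}

We place the plug between two product blocks, whose invariant manifolds cut out explicit cells on $\Sigma$. Then we choose $\psi$ and compute. Changing a lift if necessary, we may assume $a=\sum_{n\ge1}a_nt^n$. In this section $\sigma(\tau)=2\sin2\pi\tau$.

\subsection{Construction of the flow}

Choose an embedded loop in $M$ on which $\xi$ takes the value $-1$. Since $M$ is orientable, the loop has a neighborhood $S^1\times\R^{m-1}$. The torus $T^{m-2}$ embeds in $\R^{m-1}$ as a hypersurface. So we can write
\[
M=W_1\cup(\Sigma\times I)\cup W_2,\qquad\xi|\Sigma=-[d\theta],
\]
where $I$ is an interval and $\Sigma\times I$ is analytically embedded.

Fix an irrational number $\ell\in(0,\frac12)$. On each coordinate circle of $\Sigma$ mark two finite sets of vertices:
\[
\begin{array}{c|cccccc}
 &\theta&\tau&z&y_1&y_2&r_i\\ \hline
V^+&\{0\}&\{0,\frac14\}&\{0,\ell\}&\{0\}&\{0\}&\{0\}\\[2pt]
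V^-&\{0\}&\{\frac34\}&\{\frac34\}&\{0,\frac12\}&\{0\}&\{\frac12\}
\end{array}
\]
An \emph{upper cell} is a product in which each factor is a point of $V^+$ or a component of its complement. \emph{Lower cells} are defined in the same way from $V^-$.

On each circle choose an analytic Morse function whose set of local minima is $V^+$, and let $Q^+$ be the sum of these functions. Define $Q^-$ similarly, with local maxima $V^-$. Put $u^\pm=-\grad Q^\pm$. The unstable manifolds of $u^+$ are the upper cells, and the stable manifolds of $u^-$ are the lower cells.

Let $B^\pm$ be the block $[-1,1]\times\Sigma$ with the field $\pm x\,\pr_x+u^\pm$. It has the Lyapunov function $\mp x^2/2+Q^\pm$. It satisfies the transversality condition, being a product of one-dimensional flows. The block $B^+$ has no entrance, and its unstable manifolds meet each boundary component in the upper cells. The block $B^-$ has no exit, and its stable manifolds meet each boundary component in the lower cells.

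By Lemma \ref{l:fill}, make $W_1$ a block without exit and $W_2$ a block without entrance. Glue the five blocks in a chain, where the arrows show the direction of the flow:
\[
W_1\longleftarrow B^+\longrightarrow P\longrightarrow B^-\longleftarrow W_2 .
\]
At the two seams of $P$ use the identity of $\Sigma$. At the other two seams use translations of $\Sigma$. By Sard's theorem, these can be chosen so that the invariant manifolds on the two sides meet transversally. The resulting manifold is diffeomorphic to $M$. It has no closed orbits, because no block contains one and no trajectory returns to a block it has left.

\begin{lemm}\label{l:Agrad}
For every $\psi\in\Psi$, the resulting field is minus the gradient of an analytic Morse map in the class $\xi$, for an analytic metric.
\end{lemm}

\begin{proof}
Take a smooth map to $S^1$ in the class $\xi$ which equals $-\theta$ on $P$ and is constant near each zero. Its lift is a Lyapunov function on $P$. On each of the other blocks, add a large multiple of the Lyapunov function of that block. Since the blocks form a chain, we can then add constants so that all jumps at the seams are downward. Apply Proposition \ref{p:gradient}.
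\end{proof}

\subsection{Choice of $\psi$}

Since $\ell$ is irrational, there are real numbers $\beta_n$ with $n\ell+\beta_n(1-\cos4\pi n\ell)=a_n$. Put
\[
\Phi_n(\alpha)=-e\bigl(\alpha+\beta_n(1-\cos4\pi\alpha)\bigr).
\]
This is an entire periodic function, of modulus $1$ on the real line. It has mean zero, because $\Phi_n(\alpha+\frac12)=-\Phi_n(\alpha)$. The path $z\mapsto\Phi_n(nz)$, $0\le z\le\ell$, starts and ends at $-1$ and winds $a_n$ times around the origin.

Choose $\ve_n\in(0,\frac14)$ so small that the series
\[
\psi^0=R\,e(z)+\sum_{n\ge1}\frac{\ve_n}n\,\Phi_n(nz-\theta)
\]
converges in $\Psi$. Then choose numbers $\delta_{kj}>0$, for $k\neq0$, such that
\[
\sum\delta_{kj}\exp|(k,j)|<\infty,\qquad n\sum_k\delta_{k,-kn}<\ve_n/2\quad\text{for all }n\ge1 .
\]
Let $\mathcal K\subset\Psi$ be the compact set of all functions $\psi^0+\sum c_{kj}e(k\theta+jz)$ with $|c_{kj}|\le\delta_{kj}$.

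Let $\tau_n$ be the unique point of $(0,\frac14)$ where $\sigma=1/n$. Let $Y_n(z)$ be the value of $Y$ at $(0,\tau_n,z)$. By \eqref{f:resonance}, for every $\psi\in\mathcal K$,
\begin{equation}\label{f:Yn}
|Y_n(z)-\ve_n\Phi_n(nz)|<\ve_n/2 .
\end{equation}

\begin{lemm}\label{l:Atrans}
For some $\psi\in\mathcal K$ the flow satisfies the transversality condition.
\end{lemm}

\begin{proof}
Only the trajectories through $P$ remain to be considered. So we need the restriction of $\Pi$ to each upper cell to be transverse to each lower cell.

First forget the coordinate $y$. The map becomes $(\theta,\tau,z,r)\mapsto(\theta+T(\tau),\tau,z,r)$, and we claim that it is transverse on the projected cells. In each of the coordinates $\tau,z,r_i$ the sets $V^+$ and $V^-$ are disjoint. So at an intersection point at least one of the two corresponding factors is an arc. If one of the two $\theta$-factors is an arc as well, the claim follows. Otherwise both $\theta$-factors equal $\{0\}$, and $T(\tau)$ is an integer. Then $\tau\notin\{0,\frac14,\frac34\}$, since $T(\frac14)=T(\frac34)=\frac12$. Hence both $\tau$-factors are arcs and $T'(\tau)\ne0$. The vectors $\pr_\tau$ and $\pr_\tau+T'\pr_\theta$ then span the $(\theta,\tau)$-plane, which proves the claim.

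The displacement $Y$ is a complex affine function of each coefficient $c_{kj}$. At every point with $\sigma\ne0$ it is nonconstant in one of them: in $c_{1,0}$ if $T\notin\Z$, and in $c_{1,\mp n}$ if $\sigma=\pm1/n$. Near such a point, the family of maps obtained by varying this one coefficient is therefore transverse to the lower cells.

Take a small compact piece of an upper cell in $\{\sigma\ne0\}$, and a compact piece of a lower cell. Transversality on this pair is an open condition on $\psi\in\mathcal K$, and it is dense by Sard's theorem. Countably many pairs suffice, so Baire's theorem finishes the proof.
\end{proof}

\subsection{Computation of the incidence coefficient}

Fix $\psi$ as in Lemma \ref{l:Atrans}. Let $p\in B^+$ and $q\in B^-$ be the zeros corresponding to the cells
\begin{align*}
C_p&=\{\theta=0,\ 0<\tau<\tfrac14,\ 0<z<\ell,\ y=0,\ r=0\},\\
C_q&=\{\theta=0,\ \tau\ne\tfrac34,\ z\ne\tfrac34,\ 0<y_1<\tfrac12,\ y_2=0,\ r_i\ne\tfrac12\}.
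\end{align*}
These have dimensions $2$ and $m-3$, so $\ind p=3$ and $\ind q=2$. On the covering, $\theta$ is a real coordinate over $B^+\cup P\cup B^-$, and $t$ increases it by $1$. Lift $p$ and $q$ to $\theta=0$.

A trajectory from $\bar p$ to $t^n\bar q$ corresponds to a point $(\tau,z)$ of $C_p$ such that $T(\tau)=n$ and $Y\in(0,\frac12)$ modulo $\Z[i]$. There are none for $n\le0$. For $n\ge1$ we have $\tau=\tau_n$. Since $|Y_n|<\frac12$, the second condition says that $Y_n(z)$ lies on the positive real ray.

The cell $C_q$ is cooriented by $(\theta,y_2)$. So, up to a common sign, the sign of the trajectory is that of
\[
T'(\tau_n)\cdot\frac{d}{dz}\operatorname{Im}Y_n(z),
\]
and $T'<0$ on $(0,\frac14)$. With suitable orientations, $N_n(p,q)$ is therefore the algebraic number of crossings of the path $Y_n|[0,\ell]$ with the positive real ray.

By \eqref{f:Yn}, this path is homotopic to $\ve_n\Phi_n(nz)$ in $\C\setminus\{0\}$, and its endpoints stay in the left half-plane during the homotopy. Hence $N_n(p,q)=a_n$. Together with Lemma \ref{l:Agrad}, this proves Theorem A. \qed

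\section{Proof of Theorem B}

Closed orbits require trajectories which come back to the plug. In Subsections \ref{su:birth} and \ref{su:close} we close up the plug by a block with two zeros, in such a way that the zero of index $3$ has homoclinic trajectories at every level. In Subsection \ref{su:induct} we break them one level at a time. The theorem then follows from the torsion formula. Until Subsection \ref{su:end} we take $m=6$, so that $\Sigma=T^5$. Put $\eta=1/100$.

\subsection{A block with two zeros}\label{su:birth}

Let
\[
\gamma=\sin^2\pi\tau+\sin^2\pi z+\sin^2\pi y_1-\tfrac12,\qquad A=\{\theta=y_2=\gamma=0\}\subset\Sigma .
\]
Then $A$ is an analytic $2$-sphere, which bounds the ball $\{\theta=y_2=0,\ \gamma\le0\}$. The open hemisphere $A^+=A\cap\{0<y_1\le\frac14\}$ is a graph over a domain of the $(\tau,z)$-plane, in which $|\tau|,|z|<\frac14$. Let $c\in A^+$ be the point with $\tau=z=0$.

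\begin{prop}\label{p:birth}
There is a block $B=[-1,1]\times\Sigma$, with entrance $x=-1$ and exit $x=1$, having the following properties.
\begin{enumerate}
\item It has exactly two zeros $p,q$, of indices $3$ and $2$, both with $\theta=0$. Only one trajectory in $B$ joins zeros. It goes from $p$ to $q$ and is transverse.
\item The manifolds $W^u(p)$ and $W^u(q)$ meet the exit in the interior $\Delta$ and the analytic boundary $\Gamma$ of a closed disc $\bar\Delta\subset A^+$, with $c\in\Delta$.
\item The manifolds $W^s(q)$ and $W^s(p)$ meet the entrance in the interior $E$ and the analytic boundary $S$ of a smoothly embedded closed $3$-ball $\bar E$.
\item These four invariant manifolds lie in $\{|\theta|<\eta\}$.
\item On the covering where $\theta$ is real there is a Lyapunov function $F_B$ with $F_B\circ t=F_B-1$ and $|F_B+\theta|\le3\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Q_0(\theta)$ be an analytic Morse function on the circle with a minimum at $0$, a maximum at $\eta$, and no other critical points. Put $Q_1=\cos2\pi\tau+\cos2\pi z$, and
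\[
Q=Q_0(\theta)+\sin^2\pi y_2+Q_1-\gamma\,\frac{\langle\nabla Q_1,\nabla\gamma\rangle}{|\nabla\gamma|^2+\gamma^2}+C\gamma^2,\qquad u=-\nabla Q .
\]
The field $u$ is analytic and tangent to $A$, and $Q|A$ has a nondegenerate maximum at $c$. For large $C$, the Hessian of $Q$ at $c$ is positive on the normal space of $A$. Thus $c$ is a nondegenerate zero of $u$. Its unstable manifold is open in $A$, and its stable manifold is an embedded copy of $\R^3$.

Put $K(s)=\sum_i\sin^2\pi(s_i-c_i)$ for $s\in\Sigma$. On $B$ consider the field
\[
X=\bigl(x^2-\tfrac14+\lambda K(s)\bigr)\pr_x+u(s),
\]
where $\lambda$ is so large that $\lambda K>\frac14$ at all zeros of $u$ other than $c$. Its zeros are $p=(\frac12,c)$ and $q=(-\frac12,c)$. The function $Q$ decreases along every trajectory on which $s$ is not constant. So the segment from $p$ to $q$ is the only trajectory joining zeros. Along it, $W^u(p)$ and $W^s(q)$ are open in $[-1,1]\times W^u(c)$ and $[-1,1]\times W^s(c)$, hence transverse. This proves (1).

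Take neighborhoods $U'\Subset U$ of $c$, with $U\subset\{|\theta|<\eta\}$ and $U\cap A\subset A^+$. A trajectory of $u$ needs a definite time to cross $U\setminus U'$. If $\lambda$ is large, $x$ would increase by more than $2$ in this time. So the invariant manifolds of $p$ and $q$ stay in $[-1,1]\times U$, which gives (4). Fix such a $\lambda$.

Let $\chi(s)$ be a cutoff function which equals $1$ near $c$ and vanishes near the other zeros of $u$. Put
\[
H=C'Q+\chi\cdot(x/4-x^3/3)-(1-\chi)x .
\]
For $s$ near $c$ we have $XH\le-C'|u|^2-(x^2-\frac14)^2+\lambda K/4$ and $K=O(|u|^2)$. Near the other zeros of $u$ we have $XH\le-\dot x<0$. Elsewhere $|u|$ is bounded below. At $p$ and $q$ both $DX$ and $\Hess H$ are block diagonal, with positively proportional blocks up to a common sign. So $H$ is a Lyapunov function for large $C'$.

Choose a smooth nonincreasing function $\Lambda(\theta)$ which is constant near $[0,\eta]$ and satisfies $\Lambda(\theta+1)=\Lambda(\theta)-1$ and $|\Lambda+\theta|\le2\eta$. Modulo $1$, the inequality $\dot\theta<0$ holds only on $(0,\eta)$, so $X\Lambda\le0$. Then $F_B=\Lambda+\delta H$ satisfies (5) for small $\delta>0$.

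Because of $H$, each half-trajectory in $B$ either leaves $B$ or converges to a zero. All trajectories issuing from $q$ exit, so $\Gamma$ is an analytic circle in $A$. All trajectories issuing from $p$, except one, exit. So $\Delta$ is a connected open subset of $A$, and it contains $c$. The set $\Delta\cup\Gamma$ is compact, since reaching the entrance in backward time is an open condition. Hence $\Delta$ is a component of $A\setminus\Gamma$, which proves (2). In the same way, $S$ is an analytic $2$-sphere in $W^s(c)\cong\R^3$, and $E$ is the bounded component of its complement. By Alexander's theorem $\bar E$ is a ball.
\end{proof}

\subsection{Closing up the plug}\label{su:close}

We now take $\sigma(\tau)=2\tanh(\mu\sin2\pi\tau)$ with $\mu$ large. Let $\pm\tau_n$ be the points of $(-\frac14,\frac14)$ where $\sigma=\pm1/n$. Regard $\bar\Delta$ as a domain in the $(\tau,z)$-plane, and put
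\[
J_n^\pm=\{z:(\pm\tau_n,z)\in\bar\Delta\}.
\]

\begin{lemm}\label{l:mu}
One can choose $\mu$ so that, for every $n\ge1$, the lines $\tau=\pm\tau_n$ meet $\Gamma$ transversally, and $J_n^+$ is a nonempty finite union of intervals whose endpoints are distinct modulo $\frac1n\Z$.
\end{lemm}

\begin{proof}
Since $c\in\Delta$, all the sets $J_n^+$ are nonempty for large $\mu$. The function $\tau|\Gamma$ has finitely many critical values. A compact connected analytic curve meets a nontrivial translate of itself in finitely many points. So for each $n$ only finitely many values of $\tau_n$ are forbidden. As $\tau_n$ is strictly monotone in $\mu$, only countably many $\mu$ are excluded.
\end{proof}

The ball bounded by $A$ and the ball $\bar E$ both lie in the connected $5$-manifold $\{|\theta|<\eta\}$. By the disc theorem \cite[Ch.~8]{Hi}, an isotopy supported there carries the first onto the second. After a small change, its final map is analytic on $A$ and still takes $A$ onto $S$. Apply Lemma \ref{l:relative} to the coordinates of its displacement. We get an analytic diffeomorphism $G$ of $\Sigma$, isotopic to the identity, which satisfies $G(A)=S$ and moves $\theta$ by less than $3\eta$.

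Let $\mathcal H$ be a small open ball around $0$ in the Banach space of maps $h:\Sigma\to\R^5$ with $\|h\|<\infty$ and $h|A=0$. For $h\in\mathcal H$, the diffeomorphism $G_h=G\circ(\mathrm{id}+h)$ has the same properties as $G$. The ball $\bar E_h=G_h^{-1}(\bar E)$ has boundary $A$ and lies in $\{|\theta|<4\eta\}$. Denote its interior by $E_h$.

We can vary $h$ by multiplying trigonometric polynomials by $\sin2\pi\theta$, $\sin2\pi y_2$, $\gamma$, or $\sin^2\pi\theta+\sin^2\pi y_2+\gamma^2$. This gives the following property.
\begin{itemize}
\item[$(*)$] The $1$-jets of $h$ at finitely many points can be varied independently: arbitrarily at points outside $A$, and subject only to $h|A=0$ at points of $A$.
\end{itemize}

Glue the exit of $B$ to the entrance of $P$ by the identity, and the exit of $P$ to the entrance of $B$ by $G_h$. For each $(\psi,h)\in\Psi\times\mathcal H$ we obtain an analytic flow on a manifold diffeomorphic to $T^6$. Let $\bar M$ be the covering on which $\theta$ is real, with $t$ increasing $\theta$ by $1$. Put
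\[
F=F_B\ \text{ over }B,\qquad F=-\theta+x/8\ \text{ over }P .
\]
Over $P$ we have $XF\le-\frac12$. The jumps at both seams are downward, because $6\eta<\frac1{16}$. So Proposition \ref{p:gradient} applies to all these flows.

Lift $p$ and $q$ to $\theta=0$. A trajectory from $\bar p$ or $\bar q$ to $t^n\bar p$ or $t^n\bar q$ will be called a \emph{connection of level $n$}. A closed orbit has level $n$ if its lifts are shifted by $t^n$ in one period. A passage through $P$ lowers $F$ by $T-\frac18\ge\frac38$, while $|F(\bar p)-F(\bar q)|\le6\eta$. Hence every connection which passes through $P$ has level at least $1$. The only other connection is the one in $B$, of level $0$. Every closed orbit passes through $P$ and has level at least $1$.

\subsection{Prescribing the incidence coefficient}\label{su:induct}

Call $(\psi,h)$ \emph{$n$-regular} if all connections of level $\le n$ are transverse and all closed orbits of level $\le n$ are hyperbolic. By a dimension count, a transverse connection must go from $p$ to $q$. In particular, two transverse connections cannot be concatenated.

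A connection or closed orbit of bounded level passes through $P$ a bounded number of times and spends a bounded time there. So the usual compactness theorem of Morse theory applies. If the parameters converge, a sequence of such trajectories has a subsequence converging to a possibly broken trajectory, of the same level and with the same number of passages. It follows that $n$-regularity is an open condition, and that $N_0(p,q),\dots,N_n(p,q)$ are locally constant on the set of $n$-regular pairs.

Say that $\psi$ has \emph{degree $\le n$} if in \eqref{f:psi} the coefficient $c_{kj}$ vanishes unless $j=\pm kn'$ with $1\le n'\le n$.

\begin{lemm}\label{l:step}
Let $(\psi,h)$ be $(n-1)$-regular, with $\psi$ of degree $\le n-1$, and let $a_n\in\Z$. Arbitrarily close to $(\psi,h)$ there is an $n$-regular pair $(\psi',h')$, with $\psi'$ of degree $\le n$, for which $N_n(p,q)=a_n$.
\end{lemm}

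\begin{proof}
Call a connection \emph{direct} if it passes through $P$ exactly once. All perturbations below are small enough to preserve $(n-1)$-regularity.

\smallskip
\emph{Step 1: general position.} A trajectory which leaves $P$ at a point of $A$ converges to $p$ inside $B$. So a connection through $P$ leaves $P$ at some point outside $A$, unless it is direct and ends at $p$. Its exit points are distinct. By $(*)$, the image under $G_h$ of an exit point outside $A$ can be moved in any direction without affecting the other passages. The parametric transversality theorem shows that, for generic $h$, all connections are transverse except the direct ones ending at $p$.

Let $O$ be the finite set of points of $\Gamma$ with $\tau=\pm\tau_n$. By \eqref{f:resonance} and the assumption on the degree, $\Pi$ fixes each $o\in O$. The velocity $V_o$ of the curve $\Pi(\Gamma)$ at $o$ has a nonzero $\theta$-component, by Lemma \ref{l:mu} and because $T'(\pm\tau_n)\ne0$. So $V_o$ and $\pr_{y_2}$ are independent modulo $T_oA$. By $(*)$, the line $T_o\bar E_h/T_oA$ can be turned freely. Hence, for generic $h$, these two vectors are also independent modulo $T_o\bar E_h$.

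Replace $h$ by a nearby map with both generic properties. Choose an open convex cone $\Omega\subset\C\setminus\{0\}$ containing $i$, such that $V_o$ and $b$ are independent modulo $T_o\bar E_h$ for all $o\in O$ and $b\in\Omega$. Here $b$ is regarded as a vector in the $y$-plane.

\smallskip
\emph{Step 2: connections which are not direct.} Consider a limit of such connections of level $n$, for parameters tending to $(\psi,h)$. It has at least two passages through $P$. If one of its pieces has level $n$, that piece contains all the passages, so it is not direct. Thus each piece either has level $<n$ or is not direct. All pieces are therefore transverse, and so there is only one. Consequently, for all parameters near $(\psi,h)$, the non-direct connections of level $n$ are transverse, finite in number, and contribute a constant to $N_n(p,q)$.

\smallskip
\emph{Step 3: direct connections.} Let $D$ be the part of $\bar\Delta$ where $|T-n|\le\frac14$. We change $\frac14$ slightly, if necessary, so that $D$ is a surface with corners. The direct connections of level $n$ correspond to the points of $D$ which $\Pi$ takes into $\bar E_h$. Those ending at $p$ correspond to the points taken into $A$.

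Let $\Phi=(\Phi^+,\Phi^-)$ be a pair of trigonometric polynomials of mean zero, such that $\Phi^\pm(nz)\in\Omega$ at all endpoints $z$ of $J_n^\pm$. Such pairs form a convex set. Let $\Pi_{\ve\Phi}$ be the transition map of the plug for the function
\[
\psi_{\ve\Phi}=\psi+\frac\ve n\bigl(\Phi^+(nz-\theta)+\Phi^-(nz+\theta)\bigr),
\]
which has degree $\le n$. We claim that for all small $\ve>0$, uniformly for $\Phi$ in a segment:
\begin{itemize}
\item[(a)] $\Pi_{\ve\Phi}$ takes $(\tau,z)\in D$ into $A$ if and only if $\tau=\pm\tau_n$ and $\Phi^\pm(nz)=0$;
\item[(b)] $\Pi_{\ve\Phi}(\pr D)$ does not meet $\bar E_h$.
\end{itemize}

For (a), the condition $\theta=0$ forces $\tau=\pm\tau_n$. There the map only translates the point by $\ve\Phi^\pm(nz)$ in the $y$-plane, and $A^+$ is a graph over $(\tau,z)$.

For (b), the part of $\pr D$ not in $\Gamma$ is mapped outside $\{|\theta|<4\eta\}$. For $\ve=0$, the curve $\Pi(\Gamma\cap D)$ meets $A$ only in $O$. It misses $E_h$, because by Step 1 there is no connection from $q$ to $q$. So it suffices to look near a point $o\in O$. Let $\kappa$ be a local submersion to $\R^2$ vanishing on $\bar E_h$, and parametrize $\Gamma$ by $\nu$, with $\Gamma(0)=o$. Then
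\[
\kappa\bigl(\Pi_{\ve\Phi}(\Gamma(\nu))\bigr)=\nu\,d\kappa(V_o)+\ve\,d\kappa(b)+O(\nu^2+\ve^2),
\]
where $b=\Phi^\pm(nz)\in\Omega$ is the value at $o$. The vectors $d\kappa(V_o)$ and $d\kappa(b)$ are independent. So this expression is nonzero for small $\nu$ and small $\ve>0$, which proves (b).

Suppose now that $\Phi^+$ and $\Phi^-$ have no zeros on the circle. By (a) and (b), the intersection number $I(\Phi)$ of $\Pi_{\ve\Phi}|D$ with $\bar E_h$ is defined for small $\ve>0$, and it does not depend on $\ve$.

Let $\Phi_0,\Phi_1$ be two such pairs with $\Phi^-_0=\Phi^-_1$, and join them by the segment $\Phi_\rho$, $0\le\rho\le1$. By (b), the difference $I(\Phi_1)-I(\Phi_0)$ equals, up to sign, the intersection number of the homotopy $D\times[0,1]\to\Sigma$ with $A=\pr\bar E_h$. Use as normal coordinates to $A^+$ the coordinate $\theta$ and the displacement in $y$. Since $T'(\tau_n)\ne0$, we obtain from (a)
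\begin{equation}\label{f:degree}
I(\Phi_1)-I(\Phi_0)=\pm\#\bigl\{(z,\rho)\in J_n^+\times[0,1]:\ \Phi^+_\rho(nz)=0\bigr\},
\end{equation}
where $\#$ denotes the algebraic count, that is, the degree.

The right side of \eqref{f:degree} can be made any integer. Indeed, by Lemma \ref{l:mu} the endpoints $z$ of $J_n^+$ give distinct points $nz\in\R/\Z$. For $k\in\Z$, choose a smooth function $\omega_k:\R/\Z\to\R$ which equals $k$ at a fixed one of these points, vanishes at the others, and has a range of length greater than $1$. The values of $i\,e(\omega_k)$ cover the unit circle. So some multiple of this function by a positive smooth function has mean zero. Approximate that multiple by a trigonometric polynomial $\Phi^+_{(k)}$ of mean zero. It has no zeros, and its values at the endpoints lie in $\Omega$. Construct $\Phi^-$ in the same way, from a function vanishing at all the points given by the endpoints of $J_n^-$.

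For the segment from $\Phi^+_{(0)}$ to $\Phi^+_{(k)}$, the degree in \eqref{f:degree} is the sum of the increments of $\omega_k(nz)-\omega_0(nz)$ over the intervals of $J_n^+$, up to sign. This is $\pm k$. Hence $I(\Phi)$ takes every integer value.

Choose $\Phi$ so that $I(\Phi)$, with the sign given by our orientations, and the constant of Step 2 add up to $a_n$. Then put $\psi'=\psi_{\ve\Phi}$ with $\ve>0$ small.

\smallskip
\emph{Step 4: regularity.} By (a), there is now no direct connection of level $n$ ending at $p$. As in Step 1, a small change of $h$ makes all connections of level $n$ transverse. It does not change the intersection number, so $N_n(p,q)=a_n$.

There are now no broken closed orbits of level $\le n$, so the closed orbits of level $n$ form a compact family. Those which are multiple covers are hyperbolic, by $(n-1)$-regularity. A prime closed orbit leaves $P$ at distinct points outside $A$. By $(*)$ and parametric transversality, a further small change of $h$ makes the prime orbits of level $n$ nondegenerate, hence finite in number. Finally, we make each of them hyperbolic by changing the derivative of $G_h$ at one of its exit points.
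\end{proof}

\begin{prop}\label{p:two}
Let $a\in1+t\Z[[t]]$. For each indivisible class on $T^6$ there are an analytic Morse map in this class and an analytic metric such that the gradient is Kupka--Smale, there are exactly two critical points $p,q$, of indices $3$ and $2$, and $N(p,q)=a$.
\end{prop}

\begin{proof}
The pair $(R\,e(z),0)$ is $0$-regular, and $N_0(p,q)=1$ for suitable orientations. Apply Lemma \ref{l:step} successively. After the $n$-th step, choose a closed ball in $\Psi\times\mathcal H$ around the current pair. Take it of radius less than $2^{-n}$, inside the previous ball, and so small that its points are $n$-regular with $N(p,q)\equiv a \bmod t^{n+1}$. Perform the next step in the interior of this ball.

The common point of these balls gives an analytic Kupka--Smale flow with $N(p,q)=a$. Apply Proposition \ref{p:gradient}. Finally, $GL_6(\Z)$ acts transitively on the indivisible classes.
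\end{proof}

\subsection{End of the proof}\label{su:end}

We use the torsion formula in the form of \cite[Theorem B]{Hu}; see also \cite{HL,Pa3}. Let $v$ be a Kupka--Smale Riemannian gradient on a closed manifold with zero Euler characteristic. The formula says that the product of $\zeta_L(-v)$ with the torsion of the Novikov complex equals the Reidemeister torsion of $\bar M$, up to a factor $\pm t^k$.

For $T^6=T^5\times S^1$ the Reidemeister torsion is $(1-t)^{\pm\chi(T^5)}=1$. In Proposition \ref{p:two} the Novikov complex has the single differential $a$. Its torsion is $a^{\epsilon}$, where the sign $\epsilon=\pm1$ depends only on the indices. Both $a$ and $\zeta_L(-v)$ have constant term $1$, so $\zeta_L(-v)=a^{-\epsilon}$. The choice $a=w^{-\epsilon}$ proves Theorem B for $T^6$.

Now let $m\ge7$. The torus $T^5$ embeds in $\R^{m-1}$ with trivial normal bundle. So a neighborhood of a loop on which $\xi$ equals $1$ contains an analytically embedded copy of $T^6\times D^{m-6}$, and $\xi$ is indivisible on it. On this copy take the product of the flow just constructed with the linear contraction of the disc. This is a block without exit. It satisfies the transversality condition. Its closed orbits lie in $T^6\times\{0\}$, are hyperbolic, and have the same Poincar\'e indices as before.

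Make the complement a block without entrance, by Lemma \ref{l:fill}. The connected group $T^6\times SO(m-6)$ acts transitively on each component of the seam. By Sard's theorem, gluing by a generic element of this group gives the transversality condition on $M$. No new closed orbits appear. A Lyapunov function is obtained as in Lemma \ref{l:Agrad}, and Proposition \ref{p:gradient} completes the proof. \qed

\section{Proof of Theorem C}

We embed the example of Proposition \ref{p:two} in a flat torus as an invariant submanifold. Let $f_0$ and $g_0$ be the map and the metric on $T^6$ with $N(p,q)=w$. For large $\lambda$, the tensor $\lambda g_0-df_0\otimes df_0$ is an analytic metric. By the analytic isometric embedding theorem \cite{GJ}, it is induced by an analytic embedding in $\R^{d_0}$, where $d_0$ does not depend on the metric.

Map a long interval of each coordinate axis isometrically and analytically onto a small plane spiral. This gives an isometric embedding in a cube of side less than $1$ in $\R^{2d_0}$. Add $f_0$ as the first coordinate, and put $d=2d_0+1$. We have embedded $(T^6,\lambda g_0)$ isometrically as an analytic submanifold $L\subset\R^d/\Z^d$, with $x_1|L=f_0$.

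By Cartan's theorems there is an analytic function $\varphi_0$, vanishing on $L$, such that the normal derivatives of $x_1+\varphi_0$ vanish along $L$. Let $\varrho$ be the sum of the squares of finitely many global generators of the ideal sheaf of $L$. Consider
\[
f=x_1+\varphi_0+C\varrho+\varrho^2\varphi_1,\qquad\|\varphi_1\|<\infty .
\]
The Euclidean gradient of $f$ is tangent to $L$, and on $L$ it equals $\lambda^{-1}\grad_{g_0}f_0$. For large $C$, the Hessian of $f$ at $p$ and $q$ is positive on the normal space of $L$. So $W^u(p)$ and $W^u(q)$ lie in $L$. The manifolds $W^s(p)$ and $W^s(q)$ are transverse to $L$ at $p$ and $q$, hence everywhere, by invariance. Therefore all trajectories from $p$ or $q$ to a critical point are transverse, and $N(p,q)=w$, for every $\varphi_1$.

The other critical points, and the trajectories issuing from them, are disjoint from $L$. Off $L$ the differential of $\varrho^2\varphi_1$ at a point can be chosen freely. So these critical points are nondegenerate for an open dense set of $\varphi_1$.

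For a trajectory issuing from one of them and ending at a critical point, a failure of transversality is detected by a nonzero bounded solution $\alpha$ of the adjoint variational equation. This solution is orthogonal to the trajectory. The linear functional
\[
\varphi_1\longmapsto\int\langle\nabla(\varrho^2\varphi_1),\alpha\rangle
\]
is then nonzero on a smooth function supported near one point of the trajectory. It is continuous in the $C^1$-topology, so it is nonzero on some trigonometric polynomial. The parametric transversality theorem now gives the transversality condition for generic $\varphi_1$. \qed

\end{document}
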